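\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\ze}{\zeta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\uom}{\underline{\omega}}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\pd}{\partial}
\newcommand{\e}{{\mathrm e}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
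\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bn}{\overline{\nabla}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Black hole formation from the conformal boundary of AdS]{Formation of black holes in vacuum from data on the conformal boundary of anti-de Sitter space}
\author{Claude}
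\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a time-dependent deformation of the conformal boundary can make four-dimensional anti-de Sitter space collapse to a black hole under the vacuum Einstein equations. The deformation is smooth in time and analytic in the angles, and no symmetry is assumed. If it involves finitely many spherical harmonics, a closed trapped surface forms whenever the mean square of its second time derivative over a short initial interval exceeds a constant, with no upper bound on its size. Deformations that are arbitrarily small in $C^{1,\al}$ suffice. We also obtain the AdS--Vaidya model of holographic thermalization as a limit of vacuum solutions.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{S.intro}

The aim of this paper is to prove that a black hole can be created in empty anti-de Sitter (AdS) space by acting only on its boundary at infinity. The space-times that we construct contain no matter, need not have any symmetry, and coincide with AdS until the boundary metric starts to move.

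More precisely, we shall be concerned with the four-dimensional Einstein equation
\begin{equation}\label{Einstein}
\Ric(g)=-3g\,.
\end{equation}
Let $\si$ be the metric of the unit sphere $\SS^2$. The basic solution of~\eqref{Einstein} is
\begin{equation}\label{AdS}
g_{\mathrm{AdS}}=-(1+r^2)\,dt^2+\frac{dr^2}{1+r^2}+r^2\si
=\frac{-(1+z^2)\,dv^2-2\,dv\,dz+\si}{z^2}\,,
\end{equation}
where $z:=1/r$ and $v:=t-\arctan z$ is the advanced time. The conformal boundary $\{z=0\}$ is a timelike cylinder, on which $z^2g_{\mathrm{AdS}}$ induces the metric $-dt^2+\si$. In the {\em holographic prescription problem}\/ one replaces this metric by another one, equal to it for $t\leq0$, and looks for the Einstein metric that has this conformal infinity and agrees with AdS in the past. We shall write the boundary metric as
\begin{equation}\label{bdry}
\widehat g=-dt^2+\big(1+\tfrac12|H|^2\big)^{1/2}\si+H\,,
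\end{equation}
where the {\em source}\/ $H(t,\te)$ is a trace-free symmetric tensor on $\SS^2$ that vanishes for $t\leq0$. For short times this normal form is just a choice of gauge (Remark~\ref{R.gauge}).

The problem comes from the AdS/CFT correspondence~\cite{Maldacena,Witten}, in which $\widehat g$ is the background of a field theory that is initially in its vacuum state. Moving the background heats the theory up, and the gravitational counterpart of this process is expected to be the formation of a black hole. Much of the work on holographic thermalization (see e.g.~\cite{Bala}) models the process by the AdS--Vaidya metric
\begin{equation}\label{Vaidya}
g_\fm:=\frac{-\big(1+z^2-2\fm(v)z^3\big)\,dv^2-2\,dv\,dz+\si}{z^2}\,,
\end{equation}
which does not solve~\eqref{Einstein} unless the mass function $\fm$ is constant.

The rigorous theory of the holographic prescription problem has dealt with well-posedness. In Riemannian signature the basic result is due to Graham and Lee~\cite{GL}. In Lorentzian signature, Friedrich~\cite{Friedrich} proved local existence and uniqueness in four dimensions. Enciso and Kamran treated nonlinear scalar fields in~\cite{EK1} and the Einstein equation in higher dimensions in~\cite{EK2}. In~\cite{EK3} they point out that their solutions are only local in time because black holes are expected to form, and they propose the problem of finding a rigorous scenario for singularity formation. The evidence for such a scenario has been numerical or formal. Chesler and Yaffe~\cite{CY} computed the formation of a horizon for a homogeneous source in five dimensions. Bhattacharyya and Minwalla~\cite{BM} developed a perturbative expansion for sources with planar or spherical symmetry, using a scalar field in the spherical case. For a source of small amplitude $A$ and duration $\de$ on the boundary of~\eqref{AdS}, they predicted that a black hole forms when $A\gg\de^2$, and that the metric is of the form~\eqref{Vaidya} to leading order.

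Without a cosmological constant, the formation of trapped surfaces in vacuum was proved by Christodoulou~\cite{Ch09}. His theorem was extended by Klainerman and Rodnianski~\cite{KR}, to anisotropic data by Klainerman, Luk and Rodnianski~\cite{KLR}, and to scale-critical data by An and Luk~\cite{AL}; see also~\cite{An}. Luk and Rodnianski~\cite{LR} showed that shells of null dust are limits of vacuum solutions. In these works the incoming radiation is prescribed on a null hypersurface. For a negative cosmological constant and reflecting boundary conditions, Moschidis~\cite{Moschidis} obtained trapped surfaces from small data for the spherically symmetric Einstein--massless Vlasov system. We are not aware of any previous proof that a black hole can be produced from AdS through its conformal boundary.

In this paper we give such a proof. The precise statement is Theorem~\ref{T.main}, whose content is the following. The energy that the source injects up to time $T$ is measured by
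\[
m(T):=\frac1{32\pi}\int_0^T\!\!\int_{\SS^2}|\pd_t^2H|^2\,d\te\,dt\,.
\]
Suppose that $H(t)$ stays in a finite-dimensional space of analytic tensors, such as the span of the tensor harmonics up to some degree. We show that there is a constant~$K$, which depends only on this space, such that {\em a closed trapped surface forms whenever}
\begin{equation}\label{criterion}
m(T)\geq KT\qquad\text{\em for some}\qquad 0<T\leq\frac1{2K}\,.
\end{equation}
Nothing else is assumed. As in Christodoulou's criterion for spherically symmetric scalar fields~\cite{Ch91}, the source can be arbitrarily large and can depend on time in any smooth way, and no lower bound is required in individual directions.

For a pulse $H=A\,H_*(t/\de)$ with $\de$ small, the criterion holds as soon as $A\geq A_0\de^2$. This establishes collapse, in vacuum and without symmetry, in the whole range predicted in~\cite{BM}. We also treat pulses with an arbitrary nonzero analytic profile $H_*$, for which collapse occurs if $A$ is a large multiple of~$\de^2$ or any lower power of~$\de$. In particular, there are boundary metrics that are standard outside an arbitrarily short time interval, are arbitrarily close to $-dt^2+\si$ in $C^{1,\al}$ for any given $\al<1$, and create a trapped surface. By the usual causality arguments, this surface lies in a black hole region and the space-time is geodesically incomplete, whatever the boundary metric does afterwards (Proposition~\ref{P.BH}).

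These results rest on an existence theorem (Theorem~\ref{T.exist}) for a shell $0\leq v\leq\de$ that extends from the conformal boundary to the trapped region. In the shell the metric is close to~\eqref{Vaidya}, with an explicit mass function that depends on the angles. It follows that, in a thin enough shell, every AdS--Vaidya metric with nondecreasing mass function is a limit of vacuum solutions (Corollary~\ref{C.Vaidya}).

The proof does not use energy estimates. We work in Bondi--Sachs coordinates based on the ingoing null hypersurfaces. In these coordinates the radiation produced by the source is analytic in $z$, even though the source is not analytic in time. After peeling off the first three terms of the expansion at $z=0$, in the spirit of~\cite{EK1,EK2}, we construct the remainder with majorant series of the kind used by Lax~\cite{Lax} and Wagschal~\cite{Wagschal}. The weak hyperbolicity of the standard Bondi--Sachs system~\cite{GHZ} is harmless in this setting (see~\cite{Santos} for a recent symmetric hyperbolic formulation). The key point is that the estimates only involve two time derivatives of the source, in $L^2$, which is exactly what enters the mass. One can therefore stop the evolution as soon as enough energy has come in, and this is why~\eqref{criterion} needs no upper bound. To find the trapped surface we deform a sphere along the ingoing null hypersurface by solving an elliptic equation, an idea that we take from~\cite{KLR}.

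Let us also say what is not proved here. We only consider four space-time dimensions, and analyticity in the angles is essential to the method. We do not show that the threshold $\de^2$ is optimal, and we do not describe the late-time behavior of the black hole.

The paper is organized as follows. In Section~\ref{S.defs} we formulate the problem and write down the equations, and in Section~\ref{S.ineq} we introduce the function spaces. The expansion at the conformal boundary is carried out in Section~\ref{S.peel}. It leaves two free coefficients, whose evolution is derived in Section~\ref{S.balance}. The existence theorem is proved in Section~\ref{S.exist} and applied to the formation of black holes in Section~\ref{S.BH}.

\section{Definitions and notation}
\label{S.defs}

In this section we define the sources and solutions that we shall consider, and we rescale the Einstein equation so that it depends on two small parameters.

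We write $\nabla$, $\De$ and $|\cdot|$ for the connection, Laplacian and pointwise norm of~$\si$. For a trace-free symmetric tensor $Y$ on $\SS^2$ we set
\[
\sh(Y):=\big(1+\tfrac12|Y|^2\big)^{1/2}\si+Y\,.
\]
This parametrizes the metrics that have the same area form as $\si$. The inverse of $\sh(Y)$ is $\sh(-Y)$ with the indices raised by $\si$.

We identify a tensor on $\SS^2\subset\RR^3$ with its Cartesian components. Then $\nabla$ is a combination, with polynomial coefficients, of the identity and the rotation fields $\Omega_1,\Omega_2,\Omega_3$. Taking the maximum also over components, we set
\[
|u|_n:=\max_{i_1,\dots,i_n}\|\Omega_{i_1}\cdots\Omega_{i_n}u\|_{L^\infty}\,,\qquad
\|u\|_\rho:=\sum_{n=0}^\infty\frac{\rho^n}{n!}\,|u|_n\,,
\]
and we denote by $\cA_\rho$ the corresponding Banach algebra. Every real analytic tensor belongs to some $\cA_\rho$, and $\nabla^k$ is bounded from $\cA_\rho$ to $\cA_{\rho/2}$ for all $k$. Unless otherwise stated, the constants implicit in the symbol $\lesssim$ depend only on $\rho$.

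\begin{definition}\label{D.source}
A {\em source}\/ (of radius $\rho>0$) is a smooth map $H:\RR\to\cA_\rho$, with values in the trace-free symmetric tensors, that vanishes for $t\leq0$. We set
\[
M(t,\te):=\frac18\int_0^t|\pd_t^2H|^2\,dt'\,,\qquad
\cE(t):=\int_0^t\|\pd_t^2H\|_\rho^2\,dt'\,,
\]
so that $m(t)$ is the mean of $M(t,\cdot)$ over the sphere.
\end{definition}

\begin{remark}\label{R.gauge}
Given a time function $t$ on the boundary, one can choose the conformal factor and the angular coordinates so that the metric reads $-dt^2+h(t)$. The area form of $h(t)$ is constant precisely when $t$ solves the conformally invariant wave equation $\Div(|dt|\,dt)=0$. Hence any smooth conformal metric that is standard in the past takes the form~\eqref{bdry} for a short time, with a smooth $H$.
\end{remark}

We look for metrics in Bondi--Sachs form,
\begin{equation}\label{Bondi}
g=z^{-2}\Big[-\e^{2\be}(F\,dv^2+2\,dv\,dz)+h_{AB}(d\te^A-U^Adv)(d\te^B-U^Bdv)\Big]\,,
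\end{equation}
where $h(v,z)$ is a metric on $\SS^2$ with the area form of $\si$. The vector $\pd_z$ is null, ingoing and future directed. We denote by $\cM_{\de,Z}$ the union of the region $\{v<0\}$ of AdS, including its center, and the shell $\{0\leq v\leq\de,\ 0<z<Z\}$.

\begin{definition}\label{D.solution}
A {\em solution in $\cM_{\de,Z}$ with source $H$}\/ is a smooth metric that satisfies~\eqref{Einstein}, equals $g_{\mathrm{AdS}}$ for $v\leq0$, and has the form~\eqref{Bondi} in the shell, with coefficients that are smooth up to $z=0$ and satisfy $F\leq Z/(2\de)$ and
\[
(\be,U,F,h)|_{z=0}=\big(0,0,1,\sh(H(v))\big)\,.
\]
We say that $H$ {\em creates a trapped surface by time~$T$}\/ if, for some $\de\leq T$ and some~$Z$, there is such a solution and a smooth spacelike sphere in $\{v=\de,\ z\leq Z/2\}$ whose two future null expansions are negative everywhere.
\end{definition}

The bound on $F$ makes the artificial boundary $\{z=Z\}$ irrelevant. Indeed, it implies that $v$ and $z+Zv/(4\de)$ are nondecreasing along future directed causal curves in the shell. A past directed causal curve that starts in $\{z\leq Z/2\}$ therefore stays in $\{z\leq 3Z/4\}$ until it reaches the AdS region or the conformal boundary. Thus the trapped surface lies in the domain of dependence of the data, which is the region to which the uniqueness theory of~\cite{Friedrich} refers.

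Let us now rescale the shell by setting
\begin{gather*}
s:=v/\de\,,\qquad \ze:=z/Z\,,\qquad a:=\de Z\,,\qquad b:=\de/Z\,,\qquad \eta:=a+b\,,\\
f:=bF\,,\qquad V:=\de U\,.
\end{gather*}
Then $g=b\,\ze^{-2}\bar g$, with
\begin{equation}\label{gbar}
\bar g:=-\e^{2\be}(f\,ds^2+2\,ds\,d\ze)+a^{-1}h_{AB}(d\te^A-V^Ads)(d\te^B-V^Bds)\,,
\end{equation}
and AdS corresponds to $f=b+a\ze^2$. We denote by $D$ and $\cR$ the connection and the scalar curvature of $h$. From now on $d$ is the differential on the sphere, and
\[
S:=h^{-1}\pd_\ze h\,,\qquad P_A:=a^{-1}\e^{-2\be}h_{AB}\,\pd_\ze V^B\,,\qquad \tau:=D_AV^A=\nabla_AV^A\,.
\]

Let $E:=\Ric(g)+3g$. The {\em main equations}\/ $E_{\ze\ze}=E_{\ze A}=E_{AB}=0$ are
\begin{subequations}\label{main}
\begin{align}
\pd_\ze\be&=-\frac\ze{16}\tr S^2\,,\label{eq-beta}\\
\Big(\pd_\ze-\frac2\ze\Big)P&=2\Big(\pd_\ze+\frac2\ze\Big)d\be-\Div_h\pd_\ze h\,,\label{eq-P}\\
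\Big(\pd_\ze-\frac3\ze\Big)f&=-\frac{3b}\ze\e^{2\be}+2\tau-\frac\ze2\pd_\ze\tau\notag\\
&\qquad-\frac{a\ze}2\e^{2\be}\big(\cR-2\De_h\be-2|d\be|_h^2-\tfrac12|P|_h^2\big)\,,\label{eq-f}\\
\cX&=\tfrac12(\tr_h\cX)\,h\,,\label{eq-h}
\end{align}
\end{subequations}
where
\[
\cX:=\Big(\pd_\ze-\frac1\ze\Big)\pd_sh-\frac12\Big(\pd_\ze-\frac2\ze\Big)(f\,\pd_\ze h)+\cZ
\]
and $\cZ_{AB}$ is the symmetric part of
\begin{multline*}
-2a\,\e^\be D_AD_B\e^\be-\frac a2\e^{2\be}P_AP_B+h_{IA}D_B\Big(\pd_\ze-\frac2\ze\Big)V^I\\
+\Big(V^ID_I+\frac\tau2\Big)\pd_\ze h_{AB}-(\pd_\ze h_{AI})h_{BJ}(D^IV^J-D^JV^I)\,.
\end{multline*}
These are the vacuum equations~(28)--(30) and~(32) of~\cite{MW}, in which $(u,r,U,V,h)$ is replaced by $(-s,1/\ze,-V,f/\ze^3,h/a)$. They are local identities that only require the area form of $h$ to be independent of $s$ and $\ze$. The cosmological constant only affects the trace $h^{AB}E_{AB}$, where it produces the first term on the right of~\eqref{eq-f}; its coefficient can be checked on AdS.

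The remaining equations involve the outgoing null normal to the spheres,
\[
L:=\pd_s+V-\tfrac12f\,\pd_\ze\,.
\]
We shall use the classical consequence of the Bianchi identity~\cite[Section~3]{MW}: if the main equations hold, then $E(L,\pd_\ze)=0$ and $\ze^{-2}E(L,\pd_A)$ does not depend on~$\ze$; if the latter vanishes, then $\ze^{-2}E(L,L)$ does not depend on~$\ze$ either.

Throughout, $u_j$ or $[u]_j$ denotes the coefficient of $\ze^j$ in the expansion of $u$ at $\ze=0$. Thus~\eqref{Einstein} is equivalent to~\eqref{main} together with
\begin{equation}\label{supp}
[E(L,\pd_A)]_2=0\,,\qquad [E(L,L)]_2=0\,.
\end{equation}

\section{Inequalities for spaces of analytic functions}
\label{S.ineq}

Schematically, Eq.~\eqref{eq-h} gives $\pd_s\pd_\ze h$ in terms of two derivatives in $(\ze,\te)$. We therefore need spaces in which an integration in $s$ or in $\ze$ recovers one derivative of either kind. They are built on the function
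\[
\Phi(x):=\sum_{l=0}^\infty\frac{(x/3)^l}{(l+1)^6}\,.
\]
For a formal series $u=\sum_{j\geq0}u_j(s,\te)\ze^j$ with complex tensor coefficients and $s\in[0,1]$, we write
\[
\langle u\rangle_{j,n}(s):=j!\,(\rho/8)^n\,|u_j(s)|_n\,.
\]
For $0\leq k\leq4$ we define
\[
\|u\|_{\bA^k}:=\sup_{j,n,s}\frac{\langle u\rangle_{j,n}(s)}{\Phi^{(j+n+k)}(s)}\,,\qquad
\|u\|_{\bB^k}:=\sup_{j,n,s}\frac{\int_0^s\langle u\rangle_{j,n}(s')\,ds'}{\Phi^{(j+n+k)}(s)}\,.
\]
The Banach space $\bA^k$ (resp.\ $\bB^k$) consists of the series of finite norm whose coefficients are continuous (resp.\ integrable) functions of $s$ with values in $C^n(\SS^2)$ for all~$n$. The index $k$ counts the derivatives that have been lost. Notice that $\ze\in\bA^0$.

For integers $l>\lambda\geq0$ we shall also need the operator
\[
\cI_{\lambda,l}u:=\sum_{j\geq l}\frac{u_{j-1}}{j-\lambda}\,\ze^j\,,
\]
which solves the equation $(\pd_\ze-\lambda/\ze)y=u$ at the orders $\ze^{l-1}$ and higher.

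\begin{proposition}\label{P.spaces}
Let $\bX$ stand for $\bA$ or $\bB$. The following maps are bounded whenever all the superscripts lie between $0$ and $4$:
\begin{enumerate}
\item The inclusions $\bX^k\subset\bX^{k+1}$ and $\bA^{k+1}\subset\bB^k$, and $\int_0^s:\bB^k\to\bA^k$.
\item The inclusions $C([0,1],\cA_{\rho/2})\subset\bA^0$ and $L^1([0,1],\cA_{\rho/2})\subset\bB^0$.
\item The product $\bA^k\times\bX^k\to\bX^k$.
\item The operators $\pd_\ze$, $\nabla$ and $u\mapsto(u-u_0)/\ze$, from $\bX^k$ to $\bX^{k+1}$.
\item The operator $\cI_{\lambda,l}:\bX^{k+1}\to\bX^k$.
\item The map $u\mapsto u_j$ from $\bX^k$ to $\bX^{k+j}$ and, on series independent of $\ze$, the map $u\mapsto\ze^ju$ from $\bX^{k+j}$ to $\bX^k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $l$-th Taylor coefficient of $\Phi^{(k)}$ is comparable to $3^{-l}(l+1)^{k-6}$. Since $k-6\leq-2$, the coefficients of $(\Phi^{(k)})^2$ are bounded by a constant times those of $\Phi^{(k)}$, and these by a constant times those of $\Phi^{(k+1)}$. Differentiating $l$ times and evaluating at $s\in[0,1]$, we get, uniformly in $l$,
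\begin{equation}\label{Phi}
\sum_{i=0}^l\binom li\Phi^{(k+i)}(s)\,\Phi^{(k+l-i)}(s)\lesssim\Phi^{(k+l)}(s)\lesssim\Phi^{(k+l+1)}(s)\,.
\end{equation}
Item~(1) follows from the second inequality and from $\int_0^s\Phi^{(l+1)}\leq\Phi^{(l)}(s)$. Item~(2) holds because $(\rho/8)^n|u|_n\leq n!\,4^{-n}\|u\|_{\rho/2}$ and $n!\,4^{-n}\lesssim\Phi^{(n)}(0)$.

For scalar series the Leibniz rule gives
\[
\langle uy\rangle_{j,n}\leq\sum_{j',n'}\binom j{j'}\binom n{n'}\langle u\rangle_{j',n'}\langle y\rangle_{j-j',n-n'}\,.
\]
The products of binomial coefficients with $j'+n'=i$ add up to $\binom{j+n}i$, so~\eqref{Phi} implies~(3). When $\bX=\bB$ one first takes the factor $u$ out of the integral, using that the derivatives of $\Phi$ are increasing.

The remaining items follow from
\begin{gather*}
\langle(u-u_0)/\ze\rangle_{j,n}\leq\langle\pd_\ze u\rangle_{j,n}=\langle u\rangle_{j+1,n}\,,\qquad
\langle\Omega_iu\rangle_{j,n}\leq\frac8\rho\langle u\rangle_{j,n+1}\,,\\
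\langle\cI_{\lambda,l}u\rangle_{j,n}\leq(\lambda+1)\langle u\rangle_{j-1,n}\,,\qquad
j!\,\langle u_j\rangle_{0,n}=\langle u\rangle_{j,n}\,,
\end{gather*}
and from the fact that the coefficients of $\nabla$ are in $\bA^0$ by~(2).
\end{proof}

By~(3), convergent power series such as $(1+y)^{\pm1/2}$ and $\e^y$ define holomorphic maps on a small ball of $\bA^0$.

\begin{remark}\label{R.sum}
For $0<R<2$, let $\cF_R$ be the space of $s$-independent series with norm
\[
\sum_{l=0}^\infty\frac{R^l}{l!}\max_{j+n=l}\langle u\rangle_{j,n}\,,
\]
and let $\cF$ be the Fr\'echet space $\bigcap_{R<2}\cF_R$. The inequalities in the proof above show that $\cF_R$ is a Banach algebra on which $\cI_{\lambda,l}$ is bounded, uniformly in $R$, and that the operators in~(4) and~(6) are continuous on $\cF$. Summing the series embeds $\cF$ continuously in $C^\infty([0,1]\times\SS^2)$. By Taylor's formula,
\[
\|u(s)\|_{\cF_R}\leq\Phi^{(k)}(1+R)\,\|u\|_{\bA^k}\leq\Phi^{(k)}(3)\,\|u\|_{\bA^k}\,,
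\]
and $\Phi^{(k)}(3)$ is finite for $k\leq4$. In the same way, $\bA^k\subset C([0,1],\cF_R)$ and $\bB^k\subset L^1([0,1],\cF_R)$. In particular, the $\bA^k$ norm controls every $C^l$ norm in $(\ze,\te)\in[0,1]\times\SS^2$, uniformly in $s$.
\end{remark}

We conclude with an interpolation inequality that will be used in Section~\ref{S.BH}.

\begin{lemma}\label{L.interp}
Given $\rho_0>0$ and $\gamma\in(0,1)$, there are $\rho\in(0,\rho_0)$ and $K$ such that
$\|u\|_\rho\leq K\|u\|_{L^2}^{1-\gamma}\|u\|_{\rho_0}^\gamma$.
\end{lemma}

\begin{proof}
We can assume that $u$ is scalar. Let $\Pi_l$ be the projection on the spherical harmonics of degree $l$. As $\De=\sum\Omega_i^2$,
\[
l^{2k}\|\Pi_lu\|_{L^2}\leq\|\De^ku\|_{L^2}\leq\sqrt{4\pi}\,3^k(2k)!\,\rho_0^{-2k}\|u\|_{\rho_0}\,.
\]
Multiplying by $(\rho_0/2)^{2k}/(2k)!$ and summing over $k$ shows that $\|\Pi_lu\|_{L^2}$ is at most a constant times $\e^{-\rho_0l/2}\|u\|_{\rho_0}$. Each $\Omega_i$ acts on the harmonics of degree $l$ with $L^2$ norm $l$, so, with absolute constants,
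\[
\|\Pi_lu\|_\rho\lesssim(l+1)\e^{\rho l}\|\Pi_lu\|_{L^2}\lesssim(l+1)\e^{(\rho-\gamma\rho_0/2)l}\|u\|_{L^2}^{1-\gamma}\|u\|_{\rho_0}^\gamma\,.
\]
It suffices to take $\rho:=\gamma\rho_0/4$ and sum over $l$.
\end{proof}

\section{Peeling off the metric near the conformal boundary}
\label{S.peel}

We now fix a source $H$ and numbers $\de,Z$, and separate the terms of the expansion at $\ze=0$ that are dictated by the source. The relations among these first coefficients are known from the formal theory of the Bondi--Sachs gauge with a cosmological constant~\cite{CFR,PST}. We derive them here because we need them for metrics that do not yet solve~\eqref{eq-h}.

Let us set
\[
Y_0(s):=H(\de s)\,,\qquad Y_1:=b^{-1}\pd_sY_0\,,\qquad \mu:=\frac18\int_0^s|\pd_sY_1|^2\,ds'=\de Z^2M(\de s,\cdot)\,.
\]
The size of the source is measured by the two numbers
\begin{equation}\label{eps}
\ep:=Z\big(\de\,\cE(\de)\big)^{1/2}\,,\qquad
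\ep_1:=Z\sup_{t\leq\de}\|\pd_tH\|_\rho+Z^2\int_0^\de\|M-m\|_\rho\,dt\,.
\end{equation}
Here $\ep$ is the norm of $\pd_sY_1$ in $L^2_s\cA_\rho:=L^2([0,1],\cA_\rho)$, while $\ep_1$ controls $Y_1$ in $L^\infty_s\cA_\rho$ and $d\mu$ in $L^1_s\cA_{\rho/2}$. {\em In this section and the next we assume that $\eta$ and $\ep$ are smaller than a constant that depends only on $\rho$.} Then $\ep_1\lesssim\ep$. We can suppose that $\ep_1>0$, since otherwise $H$ vanishes on $[0,\de]$.

Define
\[
h_0:=\sh(Y_0)\,,\qquad C:=b^{-1}\pd_sh_0\,,\qquad \nu:=\tfrac14|C|_{h_0}^2\,.
\]
The tensor $C$ is trace-free with respect to $h_0$, and
\[
C=Y_1+\tfrac12\big(1+\tfrac12|Y_0|^2\big)^{-1/2}\langle Y_0,Y_1\rangle\,\si\,.
\]
Since $\|Y_0\|_\rho\leq b\ep_1$, it follows that
\begin{equation}\label{data}
\|h_0-\si\|_{L^\infty_s\cA_\rho}\lesssim b\ep_1\,,\quad
\|C\|_{L^\infty_s\cA_\rho}\lesssim\ep_1\,,\quad
\|\pd_s(C-Y_1)\|_{L^2_s\cA_\rho}\lesssim b\ep\ep_1\,.
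\end{equation}
By item~(2) of Proposition~\ref{P.spaces}, any fixed number of angular derivatives can be applied to these quantities at no cost.

Our unknowns are a series $p=\sum_{j\geq3}p_j\ze^j$ of $\si$-trace-free symmetric tensors and a one-form $N(s,\te)$. They range over the complex ball
\[
\cB:=\big\{(p,N):\|p\|_{\bB^0}+\|N\|_{\bA^3}<2\ep_1\big\}\,.
\]
Pointwise scalar products and squared norms are extended bilinearly to complex tensors. Given $(p,N)\in\cB$, we put
\begin{equation}\label{ansatz}
w:=\int_0^sp\,ds'\,,\qquad Y:=Y_0+\ze Y_1+\ze^2\nu Y_0+w\,,\qquad h:=\sh(Y)\,.
\end{equation}
Then
\begin{equation}\label{est-h}
\|Y\|_{\bA^0}+\|h-\si\|_{\bA^0}+\|h^{-1}-\si^{-1}\|_{\bA^0}\lesssim\ep_1\,,\qquad\|\pd_sh\|_{\bB^0}\lesssim\ep\,.
\end{equation}

The tensor $(1+\nu\ze^2)h_0+\ze C$ has $\si$-trace-free part $Y-w$, and its determinant relative to $\si$ is $(1+\nu\ze^2)^2-2\nu\ze^2=1+\cO(\ze^4)$. Moreover, $(h_0^{-1}C)^2=2\nu\,\mathrm{Id}$ by the Cayley--Hamilton theorem. Therefore
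\begin{equation}\label{exp-h}
h=h_0+\ze C+\ze^2\nu h_0+\cO(\ze^3)\,,\qquad S=h_0^{-1}C+\cO(\ze^2)\,.
\end{equation}

Eqs.~\eqref{eq-P} and~\eqref{eq-f} are resonant, so they could produce logarithms. The following proposition shows that the ansatz prevents this.

\begin{proposition}\label{P.hyp}
Let $(p,N)\in\cB$ and let $f_3(s,\te)$ be in $\bA^3$. Then Eqs.~\eqref{eq-beta}--\eqref{eq-f} have a power series solution with $\be_0=0$, $V_0=0$,
\begin{equation}\label{P2}
P_2=N-2\int_0^sd\mu\,ds'
\end{equation}
and the given coefficient $f_3$. The series $\be$, $P$ and $V$ do not depend on $f_3$. One has
\begin{gather*}
\be=-\frac\nu8\ze^2+\cO(\ze^4)\,,\qquad P=\ze\Div_{h_0}C+\cO(\ze^2)\,,\qquad V=\frac a2\ze^2h_0^{-1}P_1+\cO(\ze^3)\,,\\
f_0=b\,,\qquad f_1=0\,,\qquad f_2=\frac a2\cR_0+6b\be_2\,,
\end{gather*}
and
\begin{gather*}
\|\be\|_{\bA^0}+\|S\|_{\bA^1}+\|P\|_{\bA^1}\lesssim\ep_1\,,\qquad\|V\|_{\bA^0}+\|\tau\|_{\bA^1}\lesssim a\ep_1\,,\\
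\|f-b-a\ze^2-f_3\ze^3\|_{\bA^1}\lesssim\eta\ep_1\,.
\end{gather*}
\end{proposition}

\begin{proof}
We use Proposition~\ref{P.spaces} at each step. The bound for $S$ follows from~\eqref{est-h}. The series $\be:=-\frac1{16}\cI_{0,1}(\ze\tr S^2)$ is then $\cO(\ep_1^2)$ in $\bA^0$. It has the stated expansion because $\tr S^2=4\nu+\cO(\ze^2)$.

If $D'$ is the connection of any metric with the same area form as $h$, the divergence of a symmetric tensor $T$ is
\begin{equation}\label{div}
(\Div_hT)_A=D'_B(h^{-1}T)^B_A-\tfrac12(h^{-1}Th^{-1})^{IJ}D'_Ah_{IJ}\,.
\end{equation}
Taking $D'=\nabla$, we see that the right-hand side of~\eqref{eq-P}, which we call $R^P$, is $\cO(\ep_1)$ in $\bA^2$. Taking for $D'$ the connection of $h_0$ and using~\eqref{exp-h}, we find
\[
\Div_h\pd_\ze h=\Div_{h_0}C-\ze\,d\nu+\cO(\ze^2)\,.
\]
Hence $R^P_0=-\Div_{h_0}C$, while the resonant coefficient $R^P_1=8\,d\be_2+d\nu$ vanishes. The equation is thus solved by
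\[
P:=\ze\Div_{h_0}C+\ze^2P_2+\cI_{2,3}R^P\,,
\]
which is $\cO(\ep_1)$ in $\bA^1$ because $\|P_2\|_{\bA^3}\lesssim\ep_1$. The claims about $V:=a\,\cI_{0,1}(\e^{2\be}h^{-1}P)$ and $\tau$ follow.

The right-hand side of~\eqref{eq-f} is now $-3b/\ze-a\ze+R^f$, with $\|R^f\|_{\bA^2}\lesssim\eta\ep_1$. Its coefficients of order $\ze^{-1}$, $\ze^0$ and $\ze$ give $f_0$, $f_1$ and $f_2$, and $\|f_2-a\|_{\bA^0}\lesssim\eta\ep_1$ by~\eqref{data}. The resonant coefficient is
\[
R^f_2=-6b\be_3+\tau_2-\frac a2\cR_1\,.
\]
As $C$ is trace-free and the Ricci tensor of $h_0$ is pure trace, the variation of the scalar curvature is $\cR_1=\Div_{h_0}\Div_{h_0}C=2\tau_2/a$. Since $\be_3=0$, we get $R^f_2=0$, and we can take $f:=b+f_2\ze^2+f_3\ze^3+\cI_{3,4}R^f$.
\end{proof}

The ansatz also takes care of the first three orders of the evolution equation. Let $\cZ^\circ$ be the $\si$-trace-free part of $\cZ$ and set
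\begin{equation}\label{G}
G:=\frac12\Big(\pd_\ze-\frac2\ze\Big)(f\,\pd_\ze Y)-\cZ^\circ
+\frac12\Big(\langle\pd_\ze h,\pd_sh\rangle_h-\frac f2\tr S^2+\tr_h\cZ\Big)Y\,.
\end{equation}
This series has a simple pole at $\ze=0$, which does not contribute to $\cI_{1,3}G$.

\begin{proposition}\label{P.evol}
In the setting of Proposition~\ref{P.hyp}, Eq.~\eqref{eq-h} is equivalent to $p=\cI_{1,3}G$. Moreover,
\[
\|\cI_{1,3}G\|_{\bB^0}\lesssim\big(\eta+\ep+\|f_3\|_{\bA^3}\big)\,\ep_1\,.
\]
\end{proposition}

\begin{proof}
We have $\be=\cO(\ze^2)$, $P=\cO(\ze)$ and $V=\cO(\ze^2)$. As $\pd_\ze-2/\ze$ annihilates~$\ze^2$, it follows that $\cZ=\cO(\ze^2)$. By~\eqref{exp-h} and $\pd_sh_0=bC$,
\begin{align*}
\Big(\pd_\ze-\frac1\ze\Big)\pd_sh&=-\frac{bC}\ze+\ze\big((\pd_s\nu)h_0+b\nu C\big)+\cO(\ze^2)\,,\\
-\frac12\Big(\pd_\ze-\frac2\ze\Big)(f\,\pd_\ze h)&=\frac{bC}\ze+b\nu h_0+\cO(\ze^2)\,.
\end{align*}
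Therefore $\cX=(b\nu+\ze\,\pd_s\nu)h+\cO(\ze^2)$, and $\cX-\frac12(\tr_h\cX)h=\cO(\ze^2)$.

The latter tensor is $h$-trace-free and $\tr_h\si$ is invertible, so it vanishes if and only if its $\si$-trace-free part does. Differentiating the identities $\tr_h\pd_sh=\tr_h\pd_\ze h=0$ with respect to $\ze$ shows that the last bracket in~\eqref{G} is $\tr_h\cX$. Hence this $\si$-trace-free part is
\[
\Big(\pd_\ze-\frac1\ze\Big)\pd_sY-G=\sum_{j\geq3}\big((j-1)p_j-G_{j-1}\big)\ze^{j-1}\,,
\]
which proves the equivalence.

For the estimate, notice that $\|f\|_{\bA^1}\lesssim\eta+\|f_3\|_{\bA^3}$ and $\|\cZ\|_{\bA^2}\lesssim a\ep_1$. Once the pole is discarded, the terms of $G$ that contain $f$ are bounded in $\bA^2\subset\bB^1$ by a constant times $\|f\|_{\bA^1}\ep_1$. The term that contains $\pd_sh$ is $\cO(\ep\ep_1^2)$ in $\bB^1$ by~\eqref{est-h}. Finally, $\cI_{1,3}$ maps $\bB^1$ to $\bB^0$.
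\end{proof}

\section{Balance laws at infinity}
\label{S.balance}

The coefficients $f_3$ and $P_2$, which have been free so far, encode the energy and momentum densities on the conformal boundary. Their evolution is governed by~\eqref{supp}. We begin by computing the two components of $E$ that appear there. Let
\begin{gather*}
\Si:=\pd_sh-\tfrac12f\,\pd_\ze h+\mathcal L_Vh-\tau h\,,\qquad\chi:=\tfrac12(h^{-1}\Si+\tau\,\mathrm{Id})\,,\\
\ka:=2L\be-\tfrac12\pd_\ze f\,,\qquad\om:=d\be-\tfrac12P\,,\qquad\uom:=d\be+\tfrac12P\,,
\end{gather*}
where $\mathcal L_V$ is the Lie derivative on the sphere. Notice that $\tr_h\Si=0$.

\begin{lemma}\label{L.Ricci}
For any metric of the form~\eqref{Bondi},
\begin{align}
E(L,L)&=-L\tau+\ka\tau-\tfrac12\tau^2-\tfrac14|\Si|_h^2+a\,\e^{2\be}\big(\tfrac12\De_hf+\langle df,\uom\rangle_h\big)\notag\\
&\qquad+\ze^{-1}\big(2f\,L\be-\pd_sf-df(V)\big)\,,\label{ELL}\\
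E(L,\pd_A)&=\big(\pd_s+\mathcal L_V-\tfrac12f\,\pd_\ze+\tau+\ze^{-1}f\big)\om_A+\tfrac12(\Div_h\Si)_A\notag\\
&\qquad-\pd_A\big(\ka+\tfrac12\tau+\ze^{-1}f\big)-\tfrac14S^B_A\,\pd_Bf\,.\label{ELA}
\end{align}
\end{lemma}

\begin{proof}
Set $W:=\e^{2\be}$ and $q:=h/a$, and let $\sharp$ raise indices with $q$. Let $X,X'$ be vector fields on $\SS^2$, independent of $s$ and $\ze$. We have $\bar g(L,\pd_\ze)=-W$ and
\[
[L,\pd_\ze]=-WP^\sharp+\tfrac12(\pd_\ze f)\,\pd_\ze\,,\qquad[L,X]=[V,X]_{\SS^2}+\tfrac12df(X)\,\pd_\ze\,.
\]
Koszul's formula then shows that the connection of $\bar g$ is given by
\begin{equation}\label{conn}
\begin{gathered}
\bn_LL=\ka L+\tfrac12W\,df^\sharp\,,\qquad\bn_{\pd_\ze}L=W\uom^\sharp\,,\qquad\bn_{\pd_\ze}\pd_\ze=2(\pd_\ze\be)\,\pd_\ze\,,\\
\bn_XL=\chi X+\om(X)L\,,\qquad\bn_X\pd_\ze=\tfrac12SX+\uom(X)\,\pd_\ze\,,\\
\bn_XX'=D_XX'+W^{-1}\big(q(\chi X,X')\,\pd_\ze+\tfrac12q(SX,X')L\big)\,.
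\end{gathered}
\end{equation}
The volume form of $\bar g$ is a constant multiple of $W\,ds\,d\ze\,d\te$. Using this and~\eqref{conn}, we obtain $\Div_{\bar g}L=\ka+\tau$ and
\begin{align*}
\Div_{\bar g}\bn_LL&=L\ka+\ka(\ka+\tau)+\tfrac12W\De_qf+2W\,d\be(df^\sharp)\,,\\
\tr(\bn L\circ\bn L)&=\ka^2+\tr\chi^2+W\om(df^\sharp)\,,\\
\Div_{\bar g}\bn_XL&=D_A(\chi X)^A+2\,d\be(\chi X)+L(\om(X))+(\ka+\tau)\,\om(X)\,,\\
\tr(\bn X\circ\bn L)&=\ka\,\om(X)+\tfrac14df(SX)+\tr(\chi\circ DX)+2\,d\be(\chi X)+\om([V,X]_{\SS^2})\,.
\end{align*}
Let $T$ be $L$ or $X$. Since $\bar g(L,T)=0$, the Ricci identity and the conformal transformation law of the Ricci tensor give
\[
E(L,T)=\Div_{\bar g}\bn_TL-T(\Div_{\bar g}L)-\tr(\bn T\circ\bn L)+\frac2\ze\big(T(L\ze)-(\bn_TL)\ze\big)\,.
\]
The last term equals $(\ka f-Lf)/\ze$ if $T=L$ and $(f\om(X)-df(X))/\ze$ if $T=X$. Substituting the previous expressions and $\tr\chi^2=\frac14|\Si|_h^2+\frac12\tau^2$ yields the lemma.
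\end{proof}

We can now identify the flux of energy through the boundary. It is essential here that the error terms lose at most one derivative on the unknowns and involve no derivative of the source beyond $\pd_sC$.

\begin{proposition}\label{P.balance}
In the setting of Proposition~\ref{P.hyp}, define
\begin{align*}
Q&:=\tfrac32b\tau_3+\tfrac a2\De_{h_0}f_2-4b^2\be_4-4bf_2\be_2-\tfrac14\big([|\Si|_h^2]_2-|\pd_sY_1|^2\big)\,,\\
Q'&:=-\pd_sd\be_2+\tfrac14bP_3-\tfrac14f_2P_1+\tfrac12[\Div_h\Si]_2-\tfrac12d\tau_2-\tfrac14df_2\circ S_0\,.
\end{align*}
These quantities depend on the unknowns only through $w$ and $N$, do not involve~$f_3$, and satisfy
\[
\|Q\|_{\bB^3}\lesssim\eta\ep_1\,,\qquad\|Q'\|_{\bB^3}\lesssim(\eta+\ep)\ep_1\,.
\]
If the metric is smooth, the equations~\eqref{supp} are equivalent to
\begin{equation}\label{balance}
\pd_s(f_3+2\mu+\tau_2)=Q\,,\qquad\pd_sN=d(f_3+2\mu)+2Q'\,.
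\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{P.hyp}, the quantities $V$, $\tau$ and $df$ are $\cO(\ze^2)$, while $\om$ and $\uom$ are $\cO(\ze)$. Furthermore,
\begin{gather*}
L\be=-b\be_2\ze+(\pd_s\be_2)\ze^2-(2b\be_4+f_2\be_2)\ze^3+\cO(\ze^4)\,,\\
\ka_0=0\,,\qquad\ka_2=2\pd_s\be_2-\tfrac32f_3\,,\qquad\om_1=-\tfrac12P_1\,,\qquad\om_3=-\tfrac12P_3\,.
\end{gather*}
Collecting the coefficient of $\ze^2$ in~\eqref{ELL} and~\eqref{ELA}, we find
\begin{align*}
[E(L,L)]_2&=-\pd_s(f_3+\tau_2)-\tfrac14|\pd_sY_1|^2+Q\,,\\
[E(L,\pd_A)]_2&=\big(-\tfrac12\pd_sP_2+\tfrac12df_3+Q'\big)_A\,.
\end{align*}
In view of~\eqref{P2} and the definition of $\mu$, this gives~\eqref{balance}.

To prove the estimates, we use~\eqref{exp-h} to compute
\begin{gather*}
\Si_0=\tfrac12bC\,,\qquad\Si_1=\pd_sC-b\nu h_0\,,\\
\Si_2=-\tfrac32bh_3+\pd_s(\nu h_0)-\tfrac12f_2C+\mathcal L_{V_2}h_0-\tau_2h_0\,.
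\end{gather*}
Thus the only ingredients of $Q$ and $Q'$ that are not determined by the source are $\tau_3$, $\be_4$, $P_3$, $h_3$ and $\nabla h_3$. By~\eqref{est-h}, Proposition~\ref{P.hyp} and item~(6) of Proposition~\ref{P.spaces}, they are $\cO(\ep_1)$ in $\bA^4\subset\bB^3$. They appear linearly, with coefficients that are $\cO(b)$ in~$\bA^0$, so they contribute $\cO(b\ep_1)$.

All the other terms can be estimated in $L^1_s\cA_{\rho/2}\subset\bB^3$ by means of~\eqref{data}. The quantities $df_2$, $f_2\be_2$, $f_2P_1$ and $\tau_2$ are $\cO(\eta\ep_1)$, and $\pd_s\be_2$ and $\Si_2+\frac32bh_3$ are $\cO((\eta+\ep)\ep_1)$, together with their angular derivatives. The coefficient $[|\Si|_h^2]_2$ is the sum of $|\Si_1|_{h_0}^2$ and of terms that contain a factor $\Si_0=\cO(b\ep_1)$. By~\eqref{data} and the Cauchy--Schwarz inequality, $|\Si_1|_{h_0}^2-|\pd_sY_1|^2$ is also $\cO(b\ep_1)$. This proves the bound for $Q$. Finally, by~\eqref{div}, $[\Div_h\Si]_2$ is the sum of $\Div_{h_0}\Si_2$, of terms bilinear in $C$ and $\Si_1$, which are $\cO(\ep\ep_1)$, and of terms that contain $\Si_0$. This proves the bound for $Q'$.
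\end{proof}

\section{Holography for thin shells of radiation}
\label{S.exist}

We have now all that is needed to solve the holographic prescription problem in a shell. The depth $Z$ of the shell is a free parameter, and the term $2Mz^3$ below is allowed to dominate $1+z^2$, so the solution need not be close to AdS.

\begin{theorem}\label{T.exist}
For each $\rho>0$ there is $c>0$ with the following property. Let $H$ be a source of radius $\rho$, and suppose that
\begin{equation}\label{small}
\de\,(Z+Z^{-1})\leq c\,,\qquad\de Z^2\cE(\de)\leq c\,.
\end{equation}
Then there is a solution in $\cM_{\de,Z}$ with source $H$. In the shell it satisfies
\begin{equation}\label{approx}
|h-\si|+|\be|+\frac{|U|}Z+\frac{\big|F-\big(1+z^2-2M(v,\te)z^3\big)\big|}{1+Z^2}\lesssim\ep_1\lesssim\ep\,,
\end{equation}
where $\ep$ and $\ep_1$ are given by~\eqref{eps}. The same bound holds, with a constant that also depends on $k$, after applying $k$ of the operators $Z\pd_z$ and $\nabla$ inside each absolute value. The estimates of Proposition~\ref{P.hyp} hold as well.
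\end{theorem}

\begin{proof}
The hypothesis says that $\eta\leq c$ and $\ep^2\leq c$. Given $(p,N)\in\cB$, we construct $h$, $\be$, $P$, $V$, $Q$ and $Q'$ as in the previous sections, which does not require $f_3$. We then define
\[
f_3:=-2\mu-\tau_2+\int_0^sQ\,ds'\,.
\]
By Proposition~\ref{P.balance},
\begin{equation}\label{f3}
\|f_3+2\mu\|_{\bA^3}\lesssim\eta\ep_1\,,\qquad\|f_3\|_{\bA^3}\lesssim\eta+\ep^2\,.
\end{equation}
With this $f_3$ we construct $f$ and $G$, and we set
\[
\cT(p,N):=\bigg(\cI_{1,3}G,\ \int_0^s\big(d(f_3+2\mu)+2Q'\big)\,ds'\bigg)\,.
\]
The one-form $d(f_3+2\mu)$ is $\cO(\eta\ep_1)$ in $\bA^4\subset\bB^3$. Hence Propositions~\ref{P.evol} and~\ref{P.balance} show that, on the whole of $\cB$,
\[
\|\cT(p,N)\|_{\bB^0\times\bA^3}\lesssim(\eta+\ep)\,\ep_1\,.
\]
The map $\cT$ is a composition of bounded multilinear maps and convergent power series, so it is holomorphic on $\cB$. By Cauchy's inequality, its Lipschitz constant on the closed ball of radius $\ep_1$ is $\cO(\eta+\ep)$. If $c$ is small, $\cT$ is therefore a contraction of this ball. As it preserves real elements, its fixed point $(p,N)$ is real.

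Let us show that the fixed point is smooth in time. We extend $p$, $w$ and $N$ by zero to $s<0$. There the source vanishes, the construction gives the AdS metric, and the fixed point equations hold trivially. By Remark~\ref{R.sum}, $w$ and $N$ are continuous on $(-\infty,1]$ with values in $\cF$, and $p$ is integrable with values in each $\cF_R$. Suppose that $w$ and $N$ are of class $C^k$ with values in $\cF$. By the same remark, so are $h$, $\be$, $P$, $V$, $Q$, $Q'$, $f$ and $\cZ$. Hence $N$ is of class $C^{k+1}$. The series $G$ depends on $p$ itself only through $\pd_sh$, so the equation for $p$ reads
\[
p=\cK(s)p+G'(s)\,,\qquad\cK(s)p:=\tfrac12\cI_{1,3}\big(\langle\pd_\ze h,\sh'(Y)p\rangle_h\,Y\big)\,,
\]
where $G'$ is of class $C^k$. On each $\cF_R$ the operator $\cK(s)$ is a $C^k$ function of $s$, and its norm is $\cO(\ep_1^2)$ uniformly in $R$. Thus $p=(1-\cK)^{-1}G'$ is of class $C^k$, and $w$ is of class $C^{k+1}$.

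By induction, the series define a metric whose coefficients are smooth for $s\leq1$ and $0\leq\ze\leq1$, and which is AdS for $s\leq0$. It satisfies~\eqref{main} by Propositions~\ref{P.hyp} and~\ref{P.evol}, and~\eqref{supp} by Proposition~\ref{P.balance}. Hence it is an Einstein metric, and it has the required boundary values by construction. Finally, \eqref{f3} and Proposition~\ref{P.hyp} give
\begin{equation}\label{est-f}
\|f-(b+a\ze^2-2\mu\ze^3)\|_{\bA^1}\lesssim\eta\ep_1\,.
\end{equation}
In particular $f\leq\frac12$, that is, $F\leq Z/(2\de)$. The bounds~\eqref{approx} follow from~\eqref{est-h}, \eqref{est-f}, Proposition~\ref{P.hyp} and Remark~\ref{R.sum}, since $\eta/b=1+Z^2$, $a/\de=Z$ and $\mu/b=Z^3M$.
\end{proof}

The error $\ep_1$ can tend to zero while the injected energy stays fixed. This yields the AdS--Vaidya metrics, including those with a jump in the mass.

\begin{corollary}\label{C.Vaidya}
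There is an absolute constant $c_0>0$ such that the following holds. Let $\fm$ be a nondecreasing function on $[0,\de]$ with $\fm(0)=0$, and suppose that
\[
\de\,\big(Z+Z^{-1}+Z^2\fm(\de)\big)\leq c_0\,.
\]
Then there are sources $H_k$, supported in $[0,\de]$ and tending to zero in $C^1$, and solutions $g_k$ in $\cM_{\de,Z}$ with these sources, such that $z^2g_k\to z^2g_\fm$, with all the derivatives in $(z,\te)$, at each $v\in[0,\de]$ where $\fm$ is continuous.
\end{corollary}

\begin{proof}
Let $T_1,\dots,T_5$ be an $L^2$-orthonormal basis of the space of trace-free Hessians of spherical harmonics of degree two. These tensors are in $\cA_1$, and $\sum|T_i|^2$ is constant because the space is invariant under rotations. Choose $\xi_i\in C^\infty_{\mathrm c}(0,1)$ with disjoint supports and a common value of $\int(\xi_i'')^2$. We fix this value so that the source $H_*:=\sum\xi_iT_i$ has $M(1,\cdot)\equiv1$. With $t_i:=i\de/k$ and $\fm_i:=\fm(t_{i+1})-\fm(t_i)$, set
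\[
H_k(t):=\sum_{i=0}^{k-1}\fm_i^{1/2}\Big(\frac\de k\Big)^{3/2}H_*\Big(\frac{k(t-t_i)}\de\Big)\,.
\]
For this source and $\rho=1$ we have $\cE(\de)\lesssim\fm(\de)$, so Theorem~\ref{T.exist} applies. Moreover, $\|\pd_tH_k\|_1^2\lesssim\de\,\fm(\de)/k$, and $\|M(t)-\fm(t)\|_1\lesssim\fm_i$ for $t\in[t_i,t_{i+1}]$. Hence $\ep_1\to0$, and $M(v)\to\fm(v)$ in $\cA_1$ at the points of continuity. The result follows from~\eqref{approx}.
\end{proof}

\section{Application to the formation of black holes}
\label{S.BH}

It remains to find a trapped surface. Since $M(\de,\cdot)$ may vanish in some directions, the coordinate spheres will not do in general. Following~\cite{KLR}, we consider instead graphs in the null hypersurface $\{s=1\}$.

\begin{lemma}\label{L.graph}
Let $\psi$ be a smooth positive function on $\SS^2$. The sphere $\{s=1,\ \ze=\psi(\te)\}$ is trapped if the function
\begin{multline*}
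\Theta:=\tau+\frac f\psi+a\,\e^{2\be}\Big(\De_h\psi-\frac{|d\psi|_h^2}\psi+2\langle\uom,d\psi\rangle_h\\
-\langle d\psi\circ S,d\psi\rangle_h+2(\pd_\ze\be)|d\psi|_h^2\Big)
\end{multline*}
is negative. Here $\De_h\psi$ is computed with $\ze$ frozen, and all the coefficients are then evaluated at $\ze=\psi(\te)$.
\end{lemma}

\begin{proof}
We use the notation of the proof of Lemma~\ref{L.Ricci}. The graph has tangent vectors $e_A:=\pd_A+(\pd_A\psi)\pd_\ze$, with $\bar g(e_A,e_B)=q_{AB}$. Its future null normals are $\pd_\ze$ and
\[
L':=L+W\,d\psi^\sharp+\tfrac12W|d\psi|_q^2\,\pd_\ze\,.
\]
The area form that $g$ induces on any such graph is a constant times $\ze^{-2}d\te$, so the expansion of $\pd_\ze$ is $-2/\psi<0$. The expansion of $L'$ is
\[
-q^{AB}\bar g(L',\bn_{e_A}e_B)-\frac2\psi L'\ze\,.
\]
The second term is $(f-W|d\psi|_q^2)/\psi$. By~\eqref{conn} and $\tr S=0$, the first one is
\[
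\tau+W\big(\De_q\psi+2\uom(d\psi^\sharp)-d\psi(S\,d\psi^\sharp)+2(\pd_\ze\be)|d\psi|_q^2\big)\,.
\]
Their sum is $\Theta$.
\end{proof}

In the following criterion, the number $\La$ measures the angular complexity of the source. The exponent $25$ is not meant to be sharp; what matters is that the dependence on $\La$ is polynomial.

\begin{theorem}\label{T.trapped}
For each $\rho>0$ there is a constant $K_\rho$ with the following property. Let $H$ be a source of radius $\rho$. If there are $\de>0$ and $\La\geq1$ such that
\[
\cE(\de)\leq\La\,m(\de)\qquad\text{and}\qquad K_\rho\La^{25}\de\leq m(\de)\leq\tfrac12\,,
\]
then $H$ creates a trapped surface by time $\de$.
\end{theorem}

\begin{proof}
We write $M$ and $m$ for their values at time $\de$. The function $M/m$ is nonnegative, has mean one and is $\cO(\La)$ in $C^1$. Let $\vp$ be the solution of
\[
\De\vp=2-\frac{2M}m\,,\qquad\max\vp=0\,.
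\]
Elliptic regularity gives $\|\vp\|_{C^2}\lesssim\La$. Up to an additive constant, $\vp(\te)$ is the nonnegative function
\[
\frac1\pi\int_{\SS^2}\log\frac2{|\te-\te'|}\,\frac{M(\te')}m\,d\te'\,,
\]
where $|\te-\te'|$ is the distance in $\RR^3$. The region $|\te-\te'|\geq1/\La$ contributes at most $4\log(2\La)$ to this integral, and its complement contributes $\cO(1)$. Therefore
\[
1\leq\e^{-\vp}\leq K_1\La^4
\]
for a constant $K_1\geq1$ that depends only on $\rho$.

Let us now choose
\[
Z:=\frac{2K_1\La^4}m\,,\qquad\psi:=\frac{\e^{-\vp}}{2K_1\La^4}\,.
\]
Since $Z\geq1$, we have
\[
\eta\leq2a\lesssim\frac{\de\La^4}m\leq\frac1{K_\rho}\,,\qquad\ep^2=\de Z^2\cE(\de)\lesssim\frac{\de\La^9}m\leq\frac1{K_\rho\La^{16}}\,.
\]
Hence Theorem~\ref{T.exist} applies if $K_\rho$ is large. The function $\psi$ satisfies
\[
\La^{-4}\lesssim\psi\leq\tfrac12\,,\qquad|d\psi|\lesssim\La\psi\,,\qquad|\nabla^2\psi|\lesssim\La^2\psi\,,\qquad\De\psi-\frac{|d\psi|^2}\psi=-\psi\De\vp\,.
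\]
The quantities $h-\si$, $\nabla h$, $\be$, $\pd_\ze\be$, $\uom$, $S$ and $\tau/a$ are $\cO(\ep)$ pointwise. Using also~\eqref{est-f}, we obtain
\[
\frac\Theta{a\psi}=\frac b{a\psi^2}+1-\frac{2\mu\psi}a-\De\vp+\cO(\ep\La^8)\,.
\]
Now $b/a=Z^{-2}$, $\mu/a=ZM$ and $Z\psi=\e^{-\vp}/m$, so
\[
\frac\Theta{a\psi}=m^2\e^{2\vp}-1-\frac{2M}m\big(\e^{-\vp}-1\big)+\cO\big(K_\rho^{-1/2}\big)\leq-\frac34+\cO\big(K_\rho^{-1/2}\big)\,.
\]
This is negative if $K_\rho$ is large, and Lemma~\ref{L.graph} completes the proof.
\end{proof}

We can finally prove our main result. The source is no longer assumed to be small in any sense, because Theorem~\ref{T.trapped} will only be applied to an initial portion of it.

\begin{theorem}\label{T.main}
\begin{enumerate}
\item Let $\cV$ be a finite-dimensional space of real analytic, trace-free symmetric tensors on $\SS^2$. There is a constant $K$, depending only on $\cV$, such that any source with values in $\cV$ that satisfies $m(T)\geq KT$ for some $0<T\leq1/(2K)$ creates a trapped surface by time $T$.
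\item Let $H_*$ be any source that does not vanish identically on $[0,1]$, and let $\al\in(0,1)$. If $\de$ is small enough, then $A\,H_*(t/\de)$ creates a trapped surface by time $\de$ for every amplitude
\[
\de^{2-\al}\leq A\leq\de^{-1/\al}\,.
\]
\item For $H_*$ as in~(2), there is a constant $A_0$ such that, for each $A_1\geq A_0$ and all small enough $\de$, the source $A_1\de^2H_*(t/\de)$ creates a trapped surface by time $\de$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case~(1), $\cV$ is contained in some $\cA_\rho$. As all norms on $\cV$ are equivalent, there is $\La\geq1$ such that $\cE(t)\leq\La\,m(t)$ for all $t$ and all sources with values in~$\cV$. Take $K:=K_\rho\La^{25}$. Since $m(t)/t\to0$ as $t\to0^+$, there is $\de\in(0,T]$ with $m(\de)=K\de$. This number is at most $\frac12$, so Theorem~\ref{T.trapped} applies.

For the other two cases, let $m_*$ and $\cE_*$ be the functions associated with $H_*$. Then $m_*(1)>0$, and the source $A\,H_*(t/\de)$ has
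\[
m(x\de)=A^2\de^{-3}m_*(x)\,,\qquad\cE(x\de)=A^2\de^{-3}\cE_*(x)\,.
\]
In case~(3) the ratio $\cE(\de)/m(\de)$ is a constant and $m(\de)=A_1^2\de\,m_*(1)$, so the hypotheses of Theorem~\ref{T.trapped} hold if $A_1$ is large and $\de$ is small.

In case~(2) we have $m(\de)\geq\de^{1-2\al}m_*(1)>\de^{1-\al}$ for small $\de$. Hence there is $x\in(0,1]$ with $m(x\de)=\de^{1-\al}$, and
\[
m_*(x)=A^{-2}\de^{4-\al}\geq\de^{4+2/\al}\,.
\]
Fix $\gamma\in(0,1)$ with $25\gamma\,(4+2/\al)\leq\al/2$. Let $\rho_0$ be the radius of $H_*$, and let us regard $H_*$ as a source of the smaller radius $\rho$ given by Lemma~\ref{L.interp}. That lemma and H\"older's inequality yield
\[
\cE_*(x)\leq K'm_*(x)^{1-\gamma}\,,
\]
with $K'\geq1$ independent of $x$, $A$ and $\de$. Thus $\cE(x\de)\leq\La\,m(x\de)$ with $\La:=K'\de^{-\al/50}$. For small $\de$,
\[
K_\rho\La^{25}x\de\leq K_\rho(K')^{25}\de^{1-\al/2}\leq\de^{1-\al}=m(x\de)\leq\tfrac12\,,
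\]
so we can apply Theorem~\ref{T.trapped} at time $x\de$.
\end{proof}

\begin{remark}\label{R.small}
If $H_*$ is supported in $[0,1]$, the boundary metrics in~(3) are standard outside $[0,\de]$. As $\de\to0$ they remain bounded in $C^2$, and they converge to $-dt^2+\si$ in $C^{1,\al}$ for all $\al<1$ and in the Sobolev spaces of order less than~$\frac52$.

One can also prescribe the mass. Given $m_0>0$, let $r_+$ be the positive root of $r^3+r=2m_0$, and apply Corollary~\ref{C.Vaidya} with $Z>2/r_+$, a small $\de$, and $\fm(v):=m_0$ for $v>0$. Each $H_k$ is then a single pulse of duration $\de/k$, and for $0<v\leq\de$ the solutions converge to the Schwarzschild--AdS metric of mass $m_0$. By Lemma~\ref{L.graph}, each coordinate sphere in $\{v=\de\}$ with $1/r_+<z\leq Z/2$ is trapped for large $k$.
\end{remark}

To conclude, we record why a trapped surface signals a black hole and a singularity in this setting. The argument is that of Penrose~\cite{Penrose} and Hawking--Ellis~\cite[Section~9.2]{HE}. We use the causality theory of globally hyperbolic space-times with timelike boundary~\cite{AFS}. In these space-times $I^+$ is open, $J^+\circ I^+=I^+$, and the causal future of a compact set is closed.

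\begin{proposition}\label{P.BH}
Let $\cS$ be a trapped surface created by a source. Consider any solution of~\eqref{Einstein} that contains the region $\{v<0\}$ and a neighborhood of the causal past of~$\cS$. Suppose that it has a smooth conformal completion with connected timelike boundary, which is globally hyperbolic with the closed ball $\{t=-1\}$ of AdS as a Cauchy hypersurface. Then $J^+(\cS)$ does not meet the conformal boundary, and the solution is future null geodesically incomplete.
\end{proposition}

\begin{proof}
The set $J:=J^+(\cS)$ is closed and disjoint from the Cauchy hypersurface. If it met the boundary, by connectedness it would contain a boundary point that is not interior to $J$, and hence not in $I^+(\cS)$. A causal curve from $\cS$ to this point avoids $I^+(\cS)$. Until it first touches the boundary, it is therefore a null geodesic normal to $\cS$ without focal points. Let $x$ be a boundary defining function and $\lambda$ an affine parameter of this geodesic for $x^2g$. Its affine length for $g$ is $\int x^{-2}d\lambda=\infty$. But its initial expansion is negative, so the Raychaudhuri equation produces a focal point at a finite affine distance, which is a contradiction.

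Suppose now that all the future null geodesics normal to $\cS$ are complete. The same focusing argument shows that $\pd J$ is a compact achronal topological hypersurface without boundary, contained in the interior. The flow of a timelike vector field tangent to the conformal boundary maps it continuously and injectively into the open three-dimensional ball. This is impossible by invariance of domain.
\end{proof}

\end{document}
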